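\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\usepackage[colorlinks=true,linktocpage=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\w}{\mathrm w}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\g}{\mathsf g}
\newcommand{\TT}{\mathsf T}
\newcommand{\Press}{\mathrm{Pr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
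\DeclareMathOperator{\dist}{dist}

\title[The trace formula up to any logarithmic time]{The Gutzwiller trace formula up to any logarithmic time near Anosov energy levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an elliptic semiclassical pseudodifferential operator on a closed manifold, whose classical flow is Anosov at some energy. Its symbol may carry a perturbation that varies on a scale $h^\beta$, with $\beta<1/2$, and whose size is at most a small constant times $h^{2\beta}$.

We show that the Gutzwiller trace formula holds up to time $K|\log h|$ for every $K$, with a remainder smaller than any prescribed power of $h$. Earlier results in this setting needed $K$ to be small. We also give an explicit range of times, in terms of a topological pressure, on which the leading term suffices, and we obtain a formula that sums over all periodic orbits, for a class of test functions analogous to Selberg's.
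\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Spectral statistics and long periodic orbits}
Let $P_h$ be a semiclassical operator on a closed manifold, such as $h^2\Delta_g+V$. Its eigenvalues within a distance of about $h/L$ from an energy $E$ are counted by
\[N_f(E,L):=\Tr f\Big(\frac Lh(P_h-E)\Big).\]
When $\widehat f$ is supported in $[-1,1]$, Gutzwiller's formula predicts this number from the classical periodic orbits of period at most $L$. The semiclassical arguments for random matrix statistics \cite{Be85} use the formula with $L\to\infty$ as $h\to0$, so one would like to know for which $L$ it is true.

For a chaotic flow, two difficulties appear once $L$ is a large multiple of $|\log h|$. First, distinct periodic orbits come much closer to each other than $\sqrt h$, so that no pseudodifferential cutoff can isolate one of them. Second, the absolute values of their contributions add up to a large negative power of $h$, so that each contribution is needed with high relative accuracy. We resolve both difficulties for Anosov energy levels.

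\subsection{The semiclassical trace formula}
For bounded times, Gutzwiller's formula \cite{Gu71} has been proved in many forms; see \cite{DG75,Me92,PU95} and the coherent state proof of Combescure--Ralston--Robert \cite{CRR99}. Small multiples of $|\log h|$ were reached by Jakobson--Polterovich--Toth \cite{JPT} on negatively curved surfaces and by Schenck \cite{Sc19} in a scattering setting.

Our starting point is the recent theorem of Moy \cite[Theorem 1.1]{Moy}, which is applied to spectral statistics in \cite{Moy2}. It concerns general Anosov energy levels, and perturbations of size $h^\alpha$ varying on the scale $h^\beta$, with $2\beta<\alpha\le1$. It gives the leading term of the formula with an error $\OO(h^\epsilon)$ for $L\le\mathfrak c|\log h|$, where $\epsilon$ and $\mathfrak c$ are small and unspecified.

The closest result for longer times is due to Faure \cite{Fa07}. For quantized Anosov maps of the two-dimensional torus, he used nonstationary normal forms to reach any multiple of $|\log h|$ with an error $\OO(h^\infty)$, and he suggested that more general hyperbolic systems should behave in the same way. Faure--Tsujii \cite{FT15} treat large times for a special quantization of Anosov maps, built from the dynamics itself. To our knowledge, no analogue of Faure's theorem was available for Hamiltonian flows, apart from exact formulas such as Selberg's. This includes the case of the Laplacian on a surface of variable negative curvature.

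\subsection{Main results}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\ge2$, not necessarily orientable. The quantization $\Op_h^M$ and the seminorms $\|\cdot\|_{m,k}$ of $S^m(T^*M)$ are recalled in Appendix \ref{app}.

\begin{assum}\label{as1}
The symbol $p_0\in S^m(T^*M)$, $m>0$, is real, elliptic and independent of $h$. The number $E$ is a regular value of $p_0$, and the flow of $H_{p_0}$ on $\Sigma_0:=p_0^{-1}(E)$ is Anosov, with splitting $T\Sigma_0=\R H_{p_0}\oplus E^u\oplus E^s$.
\end{assum}

\begin{assum}\label{as2}
Let $0\le\beta<1/2$. We take $P_h=\Op_h^M(p+r)$, where $p$ and $r$ are real $h$-dependent symbols such that, for all $k\ge 0$,
\begin{equation}\label{eq:symb}
\|p\|_{m,k}\le C_kh^{-\beta(k-2)_+},\qquad \|r\|_{m,k}\le C_kh^{2-\beta(k+2)}.
\end{equation}
We also require that $\theta:=\|p-p_0\|_{m,2}\le\theta_0$, where $\theta_0>0$ is a small constant depending only on $(M,g)$, $p_0$ and $E$.
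\end{assum}

The operators $P_{h,\delta}$ of \cite{Moy} satisfy these assumptions uniformly in $\delta\in[0,h^\alpha]$, with $\theta=\OO(h^{\alpha-2\beta})$. The assumptions also cover $p=p_0+ch^{2\beta}q$ with $\|q\|_{m,k}\le C_kh^{-\beta k}$ and $c$ small, which is the endpoint $\alpha=2\beta$. Our expansions are in powers of
\[\hbar:=h^{1-2\beta}.\]

Let $\Phi^t$ be the flow of $H_p$. It is Anosov on $\Sigma:=p^{-1}(E)$, see \S\ref{sec:dyn}. Let $\PP$ be the set of its periodic orbits on $\Sigma$, including all positive and negative iterates. An element $\gamma\in\PP$ has a period $T_\gamma\ne0$, a primitive period $T_\gamma^\#>0$, an action $S(\gamma)=\int_\gamma\xi\,\dd x$ and a linearized Poincar\'e map $P_\gamma$. Its Maslov index $\mathfrak m_\gamma$ is the winding number of the weak unstable space, see \eqref{eq:maslov}. We set
\[\mathcal A_\gamma:=T_\gamma^\#\,\frac{\ee^{\ii(\frac1hS(\gamma)-\frac\pi2\mathfrak m_\gamma)}}{|\det(I-P_\gamma)|^{\frac12}},\qquad
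Z(L):=1+\sum_{\gamma\in\PP,\ |T_\gamma|\le L}|\det(I-P_\gamma)|^{-\frac12}.\]

\begin{thm}[Trace formula up to any logarithmic time]\label{thm:main}
Under Assumptions \ref{as1} and \ref{as2}, for every $K>0$ and every integer $J\ge1$ there are $C,k,h_0>0$ with the following property. If $h<h_0$, $1\le L\le K|\log h|$, and $\widehat f$ is smooth and supported in $[-1,1]$, then
\begin{equation}\label{eq:main}
\big|N_f(E,L)-N_{\rm Weyl}-N_{\rm osc}\big|\le C\,\hbar^JL^CZ(L)\,\|\widehat f\|_{C^k},
\end{equation}
where, with $J'=J+\lceil\frac{d-1}{1-2\beta}\rceil$,
\begin{align*}
N_{\rm Weyl}&=\frac1{(2\pi h)^{d-1}L}\sum_{j<J'}\hbar^j\sum_{l\le2j}\frac{\mu_{j,l}}{L^l}\,\widehat f^{(l)}(0),\\
N_{\rm osc}&=\frac1L\sum_{\gamma\in\PP}\mathcal A_\gamma\sum_{j<J}\hbar^j\sum_{l\le2j}\frac{c_{\gamma,j,l}}{L^l}\,\widehat f^{(l)}\Big(\frac{T_\gamma}L\Big).
\end{align*}
The coefficients may depend on $h$, but not on $f,L,K,J$. Moreover:
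\begin{itemize}
\item $\mu_{0,0}$ is the Liouville measure $\mu_{\rm L}(\Sigma)$, and $|\mu_{j,l}|\le C_j$.
\item $c_{\gamma,0,0}=1$, and $|c_{\gamma,j,l}|\le C_j\langle T_\gamma\rangle^{C_j}$ for all $\gamma\in\PP$. The coefficient $c_{\gamma,j,l}$ is computed from finitely many derivatives, along $\gamma$, of the metric and of the full symbol of $P_h$.
\item $Z(L)\le C_0\ee^{C_0L}$ for a fixed constant $C_0$. Hence for any $K$ and $N$, the right-hand side of \eqref{eq:main} is $\OO(h^N\|\widehat f\|_{C^k})$ as soon as $(1-2\beta)J>N+C_0K$.
\end{itemize}
\end{thm}

Let $\PP_0$ and $Z_0$ be the objects $\PP$ and $Z$ for the symbol $p_0$, and set
\[\Press:=\limsup_{L\to\infty}\frac1L\log Z_0(L).\]
This is the topological pressure of $-\frac12$ times the logarithmic unstable Jacobian, although we only use the definition above. It equals $1/2$ for the unit speed geodesic flow of a hyperbolic surface. Each $\gamma\in\PP_0$ has a continuation $\tilde\gamma\in\PP$ (Lemma \ref{lem:compare}), which is called $\gamma_\delta$ in \cite{Moy}.

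\begin{cor}[Range of the leading term]\label{cor:lead}
Suppose that $\theta=\OO(h^\kappa)$ with $0<\kappa\le1-2\beta$. Let $K>0$ and $a>\Press$. For $L$, $f$ and $N_{\rm Weyl}$ as in Theorem \ref{thm:main} with $J=1$,
\[N_f(E,L)=N_{\rm Weyl}+\frac1L\sum_{\gamma\in\PP_0}T_\gamma^\#\frac{\ee^{\ii(\frac1hS(\tilde\gamma)-\frac\pi2\mathfrak m_\gamma)}}{|\det(I-P_\gamma)|^{\frac12}}\widehat f\Big(\frac{T_\gamma}L\Big)+\OO\big(h^\kappa\ee^{aL}\|\widehat f\|_{C^k}\big).\]
\end{cor}

Thus Moy's formula holds with a power saving error for every $\mathfrak c<(\alpha-2\beta)/\Press$. If the perturbed periods and amplitudes are used, and $J$ terms are kept, Theorem \ref{thm:main} enlarges this range to $\mathfrak c<J(1-2\beta)/\Press$.

Since $K$ is arbitrary, we can also drop the support condition on $\widehat f$.

\begin{cor}[Sum over all periodic orbits]\label{cor:all}
Suppose that $\theta\to0$ as $h\to0$. Let $f$ satisfy $|\widehat f^{(l)}(t)|\le C_l\ee^{-a|t|}$ for all $l$, with $a>\Press$. Take $L=1$ and any $J\ge1$. For small $h$, the infinite series $N_{\rm osc}$ converges absolutely, and
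\[\Tr f\Big(\frac{P_h-E}h\Big)=N_{\rm Weyl}+N_{\rm osc}+\OO(\hbar^J).\]
\end{cor}

Here $\Press$ is the threshold for absolute convergence of the unperturbed series. On a hyperbolic surface, $a>1/2$ is the strip condition in Selberg's formula. Sum rules of this kind were derived formally by Sieber--Steiner \cite{SS90}.

\begin{rem}
The scope of these results is as follows.
\begin{itemize}
\item They apply to $h^2\Delta_g+V$, with $p=p_0$ and $\beta=0$. In that case $\hbar=h$, and one can take $\kappa=1$.
\item The new content lies in $N_{\rm osc}$. The Weyl term is the usual short time contribution, and \cite{Moy} states finer bounds on its coefficients. We do not keep track of the number $k$ of derivatives of $\widehat f$.
\item We make no claim for $\alpha<2\beta$, nor for times beyond the logarithmic scale.
\end{itemize}
\end{rem}

\subsection{Organization of the paper}
We never construct a parametrix for the long time propagator. In \S\ref{sec:energy} we insert a Gaussian energy cutoff of width $\sqrt h$. In \S\ref{sec:dyn} we collect uniform closing and separation estimates for periodic orbits. In \S\ref{sec:packets} we propagate wave packets over bounded times, by the method of Hepp, Hagedorn and Combescure--Robert \cite{He74,Ha81,CR97}. This gives the Weyl term in \S\ref{sec:short}.

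The main argument is in \S\ref{sec:long}. We write the trace as an integral over closed chains of $n+1$ points of $T^*M$, where $n$ is proportional to the time. Only chains with jumps of size about $\sqrt h$ contribute, and each of these follows exactly one periodic orbit. In the space of chains, distinct orbits stay at a distance bounded below, however close they come in $T^*M$. Near each orbit we reduce to a Gaussian integral in $\OO(n)$ variables. Hyperbolicity bounds its covariance by a power of $n$, which is why the corrections grow only polynomially with the period. The Gaussian integral is evaluated in \S\ref{sec:meta}, and the appendix states the facts from semiclassical calculus that we use.

Several ingredients have antecedents. The integral over chains is a discrete coherent state path integral \cite{Kl79}, and stationary phase in large dimension was studied by Fujiwara \cite{Fu91}. That exponentially many errors can be summed at any logarithmic time, if each is a high power of $h$, is a principle used in \cite{Fa07,An08,NZ09}. For the propagation of a single wave packet over long times, which we avoid, see \cite{Ta26}.

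\subsection{Notations and conventions}
We normalize the Fourier transform by
\[f(x)=\int_\R\ee^{-\ii tx}\widehat f(t)\,\dd t.\]
This sign matches the propagator $\ee^{-\ii tP_h/h}$. It is opposite to the one declared in \cite{Moy}, which makes no difference for even $f$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$, $k_+=\max(k,0)$ and $D=-\ii\partial$. Scalar products are linear in the first variable. Norms and distances on $T^*M$ refer to the Sasaki metric.

The constants $c,C,C_N$ may change from line to line. They depend on $p,r$ only through the constants in Assumption \ref{as2}, and never on $h$, on the length of a chain, or on the orbit. The parameter $h$ is always small, and we set
\[\eps:=\hbar^{1/2},\qquad\text{so that}\qquad\sqrt h=h^\beta\eps.\]

\section{Energy localization}\label{sec:energy}

Let $U(t)=\ee^{-\ii t(P_h-E)/h}$ and
\begin{equation}\label{eq:G}
G:=\exp\Big(-\frac{(P_h-E)^2}{2h}\Big)=\frac1{\sqrt{2\pi}}\int_\R\ee^{-\sigma^2/2}\,U(\sqrt h\sigma)\,\dd\sigma.
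\end{equation}
For a Schwartz function $\psi$ on $\R$, define
\[\NN(\psi):=\Tr\int\psi(t)U(t)\,\dd t,\qquad \NN_G(\psi):=\int\psi(t)\Tr\big(GU(t)\big)\,\dd t.\]
Thus $N_f(E,L)=\NN(\psi)$ for $\psi(t)=L^{-1}\widehat f(t/L)$.

\begin{lem}\label{lem:energy}
There is $k_0$ such that $|\NN(\psi)|\le Ch^{-d}\|\psi\|_{W^{k_0,1}}$ and, for all $N$,
\[\NN(\psi)=\sum_{j<N}\frac{(-h/2)^j}{j!}\NN_G(\psi^{(2j)})+\OO\big(h^{N-d}\|\psi\|_{W^{2N+k_0,1}}\big).\]
\end{lem}

\begin{proof}
Let $\varphi(x)=\int\ee^{-\ii tx}\psi(t)\dd t$, so that $\NN(\psi)=\Tr\varphi((P_h-E)/h)$ and $|\varphi(x)|\le C_k\|\psi\|_{W^{k,1}}\langle x\rangle^{-k}$. The first bound follows from Proposition \ref{prop:calc}(i). Replacing $\psi$ by $-\psi''$ multiplies $\varphi$ by $x^2$. So the second bound follows in the same way from
\[0\le1-\ee^{-u}\sum_{j<N}\frac{u^j}{j!}\le u^N,\qquad u=\frac{hx^2}2.\qedhere\]
\end{proof}

\section{Classical dynamics}\label{sec:dyn}

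Only the $C^2$ bound on $p$ is used in this section. Fix a small $c_0>0$. For $\theta_0$ small, the invariant set $\Omega:=\{|p-E|\le c_0\}$ lies in a fixed compact neighborhood of $\Sigma_0$ on which $|\dd p|\ge c$. Since $H_p$ is bounded in $C^1$ there, we can fix $\tau>0$ such that
\begin{equation}\label{eq:tau}
\dist(\Phi^t\rho,\rho)\ge c|t|\qquad\text{for }\rho\in\Omega,\ |t|\le6\tau.
\end{equation}
In particular, all positive periods exceed $6\tau$.

\begin{defi}
A \emph{chain} of length $n\ge1$ is a tuple $(t;\rho_0,\dots,\rho_n)$ with $\rho_j\in\Omega$ and $t-n\tau\in[\tau,5\tau]$. We set $\tau_j=\tau$ for $j<n$, $\tau_n=t-n\tau$, and $\rho_{n+1}=\rho_0$. The \emph{jumps} of the chain are the numbers $\dist(\Phi^{\tau_j}\rho_j,\rho_{j+1})$, $0\le j\le n$.
\end{defi}

Let $\gamma\in\PP$ satisfy $T_\gamma-n\tau\in[\tau,5\tau]$, and let $s\in\R$. The time $T_\gamma$ and the points $\gamma_j=\gamma(s+j\tau)$, $0\le j\le n$, form a chain with zero jumps. Put $A_j=\dd\Phi^{\tau_j}(\gamma_j)$. Let $\mathcal E_s$ be the space of tuples
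\[w=(\sigma,z_0,\dots,z_n),\qquad\sigma\in\R,\quad z_j\in T_{\gamma_j}T^*M,\quad z_0\perp H_p(\gamma_0).\]
We write $|w|_\infty=\max(|\sigma|,|z_0|,\dots,|z_n|)$ and
\[\mathcal D(w):=\max\Big(|\dd p(\gamma_0)z_0|,\ \max_{j<n}|z_{j+1}-A_jz_j|,\ |z_0-A_nz_n-\sigma H_p(\gamma_0)|\Big).\]

\subsection{Closing and separation of orbits}
The first two statements below are the Anosov closing lemma and expansiveness. We recall the classical argument (compare \cite[\S6.4]{KH95}), because we need uniformity in $p$ and the linear estimate (iii).

\begin{lem}\label{lem:closing}
For $\theta_0$ small, there are $\nu_0,C>0$ such that the following holds for all $n\ge1$ and $\nu\le\nu_0$.
\begin{enumerate}[\normalfont(i)]
\item Consider a chain whose jumps are at most $\nu$, with $|p(\rho_j)-E|\le\nu$ for all $j$. There are $\gamma\in\PP$ and times $t_0<\dots<t_{n+1}=t_0+T_\gamma$ such that
\[\dist(\gamma(t_j),\rho_j)+|t_{j+1}-t_j-\tau_j|\le C\nu,\qquad 0\le j\le n.\]
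\item Let $(\gamma,s)$ and $(\gamma',s')$ define chains of length $n$, with $|T_\gamma-T_{\gamma'}|\le\nu$ and $\dist(\gamma_j,\gamma'_j)\le\nu$ for all $j$. Then $\gamma=\gamma'$ in $\PP$, and $\gamma'(s')=\gamma(s+u)$ for some $|u|\le C\nu$.
\item For all $w\in\mathcal E_s$, we have $|w|_\infty\le Cn^2\mathcal D(w)$.
\end{enumerate}
\end{lem}

\begin{proof}
\textbf{1.} Let $\pi$ be the nearest point projection onto $\Sigma_0$. By the implicit function theorem, $\pi:\Sigma\to\Sigma_0$ is a diffeomorphism, and $X:=\pi_*(H_p|_\Sigma)$ satisfies $\|X-H_{p_0}\|_{C^1}\le C\theta$. The Anosov property is open \cite{An67}, so $X$ is Anosov. Equip $E^u\oplus E^s$ with a continuous adapted norm, for which the unperturbed flow contracts $E^s$ in the future, and $E^u$ in the past, by the factor $\ee^{-c|t|}$.

Take a chain as in (i). Move each $\rho_j$ by $\OO(\nu)$ to a point of $\Sigma$, and let $x_j$ be the image of that point under $\pi$. The exponential map of $\Sigma_0$, restricted to $E^u(x_j)\oplus E^s(x_j)$, parametrizes a disc transverse to $X$. Let $F_j$ be the Poincar\'e map of $X$ from the $j$-th disc to the next one, with transit time close to $\tau_j$. It is defined on a ball $|\zeta|\le\nu_1$. We have $|F_j(0)|\le C\nu$, and the transit time from $\zeta$ is $\tau_j+\OO(\nu+|\zeta|)$.

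If $\theta=\nu=0$, then $\dd F_j(0)$ is the linearized flow on $E^u\oplus E^s$. By uniform continuity of the splitting, there are therefore block diagonal maps $\Lambda_j=\Lambda_j^u\oplus\Lambda_j^s$, with $\|\Lambda_j^s\|$ and $\|(\Lambda_j^u)^{-1}\|$ at most $\ee^{-c\tau/2}$, such that $\sup_{j,\zeta}\|\dd F_j(\zeta)-\Lambda_j\|$ is as small as we like when $\nu_1,\nu_0,\theta_0$ are small.

\textbf{2.} On cyclic sequences $\zeta=(\zeta_j)_{j\in\mathbf Z/(n+1)}$ with the supremum norm, define
\[\mathcal F(\zeta)_{j+1}=\zeta_{j+1}-F_j(\zeta_j),\qquad(\mathcal L\zeta)_{j+1}=\zeta_{j+1}-\Lambda_j\zeta_j.\]
Summing a geometric series forward on $E^s$ and backward on $E^u$ gives $\|\mathcal L^{-1}\|\le C_1$, independently of $n$. We arrange that $\|\dd\mathcal F-\mathcal L\|\le1/(2C_1)$, and take $\nu_0$ small compared with $\nu_1$. Then $\mathrm{Id}-\mathcal L^{-1}\mathcal F$ is a $\frac12$-contraction of the ball $|\zeta|_\infty\le\nu_1$. Hence $\mathcal F$ has exactly one zero in this ball, that zero is $\OO(\nu)$, and
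\begin{equation}\label{eq:inv}
\|\dd\mathcal F(\zeta)^{-1}\|\le2C_1\qquad\text{for }|\zeta|_\infty\le\nu_1.
\end{equation}
The zero is the orbit required in (i). For (ii), take $x_j=\pi(\gamma_j)$, so that $\mathcal F(0)=0$. The orbit $\pi(\gamma')$ crosses the discs at times $s'+j\tau+\OO(\nu)$. The crossing points form a zero of $\mathcal F$ of size $\OO(\nu)$, so they all vanish. This proves (ii).

\textbf{3.} For (iii), keep $x_j=\pi(\gamma_j)$ and assume $\mathcal D(w)\le1$. The flow preserves $\dd p$, so $|\dd p(\gamma_j)z_j|\le Cn$. After changing each $z_j$ by $\OO(n)$, we have $z_j\in T\Sigma$, and we write $\dd\pi\,z_j=a_jX+\zeta_j$ with $\zeta_j\in E^u\oplus E^s$. The linearized flow of $X$ at time $\tau_j$ sends $aX+\zeta$ to $(a+\OO(|\zeta|))X+\dd F_j(0)\zeta$. Hence $\dd\mathcal F(0)\zeta=\OO(n)$, and $\zeta=\OO(n)$ by \eqref{eq:inv}. The orthogonality condition on the original $z_0$ now gives $a_0=\OO(n)$. Finally, $a_{j+1}-a_j=\OO(n)$ for $j<n$, and $a_0-a_n-\sigma=\OO(n)$. Adding these proves (iii).
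\end{proof}

\subsection{Comparison with the unperturbed flow}

\begin{lem}\label{lem:compare}
We have $\#\{\gamma\in\PP:|T_\gamma|\le L\}+Z(L)\le C_0\ee^{C_0L}$. Continuation in the symbol defines a bijection $\gamma\mapsto\tilde\gamma$ from $\PP_0$ to $\PP$. It preserves the number of iterations and the Maslov index, and
\[|T_{\tilde\gamma}-T_\gamma|+\bigg|\log\frac{|\det(I-P_{\tilde\gamma})|}{|\det(I-P_\gamma)|}\bigg|\le C\theta|T_\gamma|.\]
\end{lem}

\begin{proof}
It suffices to consider positive periods. By Lemma \ref{lem:closing}(ii), the chains of length $n$ attached to distinct orbits are $\nu_0$-separated in the supremum metric, so there are at most $C^{n+2}$ such orbits. At the zero of $\mathcal F$ corresponding to $\gamma$, the cyclic block structure gives $\det\dd\mathcal F=\det(I-P_\gamma)$. By \eqref{eq:inv}, this has modulus at least $C^{-n-1}$. The first claim follows.

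A chain taken along $\gamma\in\PP_0$ satisfies Lemma \ref{lem:closing}(i) for $p$ with $\nu=C\theta$. We obtain an orbit $\tilde\gamma$ whose period obeys the stated bound. As the fixed point of a contraction, it depends continuously on $p$ in the $C^2$ topology. So does its unstable space, and therefore the integer $\mathfrak m_{\tilde\gamma}$ is constant. By structural stability \cite{An67}, a homeomorphism close to the identity maps the oriented orbits of $H_{p_0}$ onto those of $X$. Since the zero of $\mathcal F$ is unique, it maps $\gamma$ to $\pi(\tilde\gamma)$. Thus $\gamma\mapsto\tilde\gamma$ is a bijection that respects iteration.

The Poincar\'e maps for $p$ and $p_0$ differ by $\OO(\theta)$ in $C^1$, those for $p_0$ are bounded in $C^2$, and the two zeros differ by $\OO(\theta)$. So the two differentials $\dd\mathcal F$ differ by $\OO(\theta)$. By \eqref{eq:inv}, the ratio of their determinants is a product of $\OO(n)$ eigenvalues, each equal to $1+\OO(\theta)$.
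\end{proof}

\section{Wave packets}\label{sec:packets}

\subsection{A resolution of the identity}
Fix $\chi\in C_c^\infty(\R,[0,1])$, equal to $1$ near $0$, with support small compared with the injectivity radius. Define $\Theta$ by $\dd\mathrm{vol}(x')=\Theta(x,x')\dd v$, where $x'=\exp_xv$. For $\rho=(x,\xi)$, set
\[\phi_\rho(x'):=\frac{c_h}{(\pi h)^{d/4}}\,\frac{\chi(|v|)}{\sqrt{\Theta(x,x')\Theta(x',x)}}\,\exp\Big(\frac{\ii\,\xi\cdot v}h-\frac{|v|^2}{2h}\Big),\]
where $c_h^{-2}=(\pi h)^{-d/2}\int\chi(|v|)^2\ee^{-|v|^2/h}\dd v=1+\OO(h^\infty)$. Let $\dd\mu=(2\pi h)^{-d}\dd x\,\dd\xi$ and
\[\Pi u:=\int_\Omega\langle u,\phi_\rho\rangle\phi_\rho\,\dd\mu(\rho).\]

\begin{lem}\label{lem:Pi}
We have $0\le\Pi\le1$ and $\|(1-\Pi)G\|_{\rm tr}=\OO(h^\infty)$.
\end{lem}

\begin{proof}
Plancherel's formula in $\xi$ gives
\[\int_{T^*M}|\langle u,\phi_\rho\rangle|^2\dd\mu=\frac{c_h^2}{(\pi h)^{d/2}}\iint|u(x')|^2\,\frac{\chi(|v|)^2\ee^{-|v|^2/h}}{\Theta(x',x)}\,\dd\mathrm{vol}(x)\,\dd\mathrm{vol}(x').\]
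Integrating over $x$ in normal coordinates centered at $x'$, we find $\|u\|^2$. Hence $0\le\Pi\le1$, and $1-\Pi$ is given by the same integral as $\Pi$, taken over $T^*M\setminus\Omega$.

Let $\chi_1$ be a smooth cutoff equal to $1$ near $E$ and supported in $[E-\frac{c_0}2,E+\frac{c_0}2]$. By Proposition \ref{prop:calc}(i), $\|(1-\chi_1(P_h))G\|_{\rm tr}=\OO(h^\infty)$. By Proposition \ref{prop:calc}(ii), the symbol of $\chi_1(P_h)$ is supported at distance at least $c\langle\xi\rangle$ from any $\rho\notin\Omega$. Integration by parts, together with $\|\phi_\rho\|_{H_h^{-N}}\le C_N\langle\xi\rangle^{-N}$ for the remainder, gives $\|\chi_1(P_h)\phi_\rho\|\le C_Nh^N\langle\xi\rangle^{-N}$ for such $\rho$. Integrating in $\rho$, we get $\|(1-\Pi)\chi_1(P_h)\|_{\rm tr}=\OO(h^\infty)$.
\end{proof}

\subsection{Rescaled coordinates}
Let $\rho=(x,\xi)\in\Omega$. The chart $\exp_x$ induces canonical coordinates on $T^*M$ in which $\rho=(0,\xi)$. For $z=(a,b)\in T_xM\times T_x^*M\simeq T_\rho T^*M$, let $\rho\oplus z$ be the point with coordinates $(a,\xi+b)$. For a Schwartz function $u$ on $T_xM$, let $W_\rho u$ be the half-density on $M$ given in this chart by
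\[h^{-d/4}\chi(|y|)\,\ee^{\ii\xi\cdot y/h}\,u(y/\sqrt h)\,|\dd y|^{1/2}.\]
With $\|u\|_k:=\sum_{|\alpha|+|\alpha'|\le k}\|y^\alpha\partial^{\alpha'}u\|_{L^2}$, we have $\|W_\rho u\|\le\|u\|_0$ and
\begin{equation}\label{eq:isom}
\langle W_\rho u,W_\rho u'\rangle=\langle u,u'\rangle+\OO(h^N\|u\|_{2N}\|u'\|_0).
\end{equation}
On $T_xM$, we denote by $q^\w$ the Weyl quantization with Planck constant $1$. We set
\[\TT_zu(y)=\ee^{\ii b\cdot(y-a)}u(y-a),\qquad\g_0(y)=\pi^{-d/4}\ee^{-|y|^2/2},\qquad\g_z=\TT_z\g_0.\]

\begin{defi}
A sequence of polynomials $(q_j)_{j\ge0}$, which may depend on $h$ and on other parameters, is \emph{admissible} if $q_0=1$, $q_j(-w)=(-1)^jq_j(w)$, and the degree and coefficients of $q_j$ are bounded in terms of $j$ alone. We write $F\approx F^0$ on a given domain if, for some admissible sequence and all $N$,
\[\Big|F(w)-F^0(w)\sum_{j<N}\eps^jq_j(w)\Big|\le C_N\eps^N\langle w\rangle^{C_N}.\]
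\end{defi}

In the rest of this section, $(q_j)$ denotes an admissible sequence that may change from one formula to the next.

\begin{lem}\label{lem:nearby}
For $\rho=(x,\xi)\in\Omega$ and $z=(a,b)$ with $|z|\le h^{-1/4}$, we have in $L^2(M)$
\begin{equation}\label{eq:nearby}
\phi_{\rho\oplus\sqrt hz}=\ee^{-\ii\xi\cdot a/\sqrt h}\,W_\rho\Big(\sum_{j<N}\eps^jq_j(y,z)\g_z(y)\Big)+\OO(\eps^N\langle z\rangle^{C_N}).
\end{equation}
For $\rho,\rho'\in\Omega$, we have
\begin{equation}\label{eq:overlap}
|\langle W_\rho u,\phi_{\rho'}\rangle|\le C_N\|u\|_{C_N}\big\langle\dist(\rho,\rho')/\sqrt h\big\rangle^{-N}.
\end{equation}
\end{lem}

\begin{proof}
Work in normal coordinates at $x$, and let $v(a,y)=\exp_a^{-1}(y)$. The half-density $\phi_{\rho\oplus z}$ reads
\begin{gather*}
c_h(\pi h)^{-d/4}\ee^{\ii\xi\cdot(y-a)/h}A(a,y)\,\ee^{\Psi(z,y)/h},\\
\Psi(z,y)=\ii(\xi+b)\cdot v(a,y)-\ii\xi\cdot(y-a)-\tfrac12\dist(a,y)^2.
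\end{gather*}
The functions $A$ and $\Psi$ are smooth and independent of $h$, with $A(0,0)=1$ and $\operatorname{Re}\Psi\le-c|y-a|^2$. The Christoffel symbols vanish at the origin, so $v=y-a+\OO(|(a,y)|^3)$. Hence
\[\Psi=\ii b\cdot(y-a)-\tfrac12|y-a|^2+\OO(|(z,y)|^3).\]
The function $A(\delta a,\delta y)\exp(\delta^{-2}\Psi(\delta z,\delta y))$ is therefore smooth in $\delta$, with $N$-th derivative $\OO(\langle(y,z)\rangle^{3N}\ee^{-c|y-a|^2})$. It is even in $(\delta,y,z)$. Taylor's formula at $\delta=0$, evaluated at $\delta=h^\beta\eps$, gives \eqref{eq:nearby}. The constant $c_h$ and the cutoff in $W_\rho$ contribute $\OO(h^\infty)$.

If the base points of $\rho$ and $\rho'$ are at distance at least $c$, then \eqref{eq:overlap} follows from spatial decay. Otherwise $\rho'=\rho\oplus\sqrt hz$ with $\sqrt h|z|$ comparable to $\dist(\rho,\rho')$. Since $v=y-a+\OO(|y-a|^2)$, the formula above shows that $\phi_{\rho'}=W_\rho\TT_zu'+\OO(h^\infty)$, with $u'$ bounded in the Schwartz space. We conclude by \eqref{eq:isom} and the rapid decay of $\langle u,\TT_zu'\rangle$ in $z$.
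\end{proof}

\subsection{Propagation over bounded times}
Let $S(t,\rho)=\int_0^t\xi\cdot\dot x\,\dd s-t(p(\rho)-E)$, where the integral is taken along the orbit of $\rho$.

\begin{lem}\label{lem:prop}
There is a cocycle $\MM(t,\rho)$ of metaplectic operators quantizing $\dd\Phi^t(\rho)$, continuous in $t$ and equal to the identity at $t=0$, such that the following estimates hold in $L^2(M)$.
\begin{enumerate}[\normalfont(i)]
\item For $\rho\in\Omega$ and $|t|\le6\tau$,
\[U(t)W_\rho u=\ee^{\ii S(t,\rho)/h}\,W_{\Phi^t\rho}\sum_{j<N}\eps^jq_j^\w\MM(t,\rho)u+\OO(\eps^N\|u\|_{C_N}).\]
\item For $\rho\in\Sigma$, $\sigma\in\R$ and $\lambda=\dd p(\rho)$, with $q_j$ a polynomial in $\sigma$ and the phase space variables,
\[U(\sqrt h\sigma)W_\rho u=W_\rho\sum_{j<N}\eps^jq_j(\sigma,\cdot)^\w\ee^{-\ii\sigma\lambda^\w}u+\OO(\eps^N\langle\sigma\rangle^{C_N}\|u\|_{C_N}).\]
\item For $\rho\in\Omega$, $\ \|GW_\rho u\|\le C_N\|u\|_{C_N}\langle(p(\rho)-E)/\sqrt h\rangle^{-N}$.
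\end{enumerate}
\end{lem}

\begin{proof}
\textbf{1.} Write $\Phi^t\rho=(x(t),\xi(t))$. Identify $T_{x(t)}M$ with $\R^d$ by a parallel orthonormal frame, and consider the moving chart $e_t=\exp_{x(t)}$. Let $V_t=(\dd e_t)^{-1}\partial_te_t$. All its $y$-derivatives are bounded. On half-densities, $-\ii h$ times the Lie derivative along $V_t$ has semiclassical Weyl symbol $V_t\cdot\xi$. So by Proposition \ref{prop:calc}(iii), the operator $hD_t+P_h$ reads in the moving chart
\[hD_t+\Op_h^\w(a_t+r_t),\qquad a_t=p_t-V_t\cdot\xi.\]
Here $p_t$ is the expression of $p$ in the chart, and $r_t$ obeys the bounds \eqref{eq:symb} on $r$. The Hamiltonian $a_t$ generates $\Phi^t$ in the moving coordinates, where the orbit of $\rho$ is $(0,\xi(t))$. At this point we therefore have
\begin{equation}\label{eq:ham}
\partial_\xi a_t=0,\qquad\partial_ya_t=-\dot\xi,\qquad a_t=E-\partial_tS.
\end{equation}

Apply Taylor's formula to $(a_t+r_t)((0,\xi(t))+\sqrt hz)$. By \eqref{eq:symb}, the term of degree $j+2$ coming from $a_t$ has coefficients $\OO(h^{1+j/2-\beta j})=\OO(h\eps^j)$. The term of degree $j-2$ coming from $r_t$ has coefficients of the same size. Call the sum of these two terms $h\eps^jH_j(t,z)$. Then $H_j$ has bounded coefficients and parity $(-1)^j$, and $H_0$ is the quadratic part of $a_t$. The remainder after the terms $j<N$ is $\OO(h\eps^N\langle z\rangle^{C_N})$, together with all its derivatives. Its quantization thus maps $v$ to $\OO(h\eps^N\|v\|_{C_N})$ in $L^2$.

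By \eqref{eq:ham}, the terms of degree $0$ and $1$ of $a_t-E$ cancel the time derivative of the phase $S+\xi(t)\cdot y$. We obtain
\begin{multline*}
(hD_t+P_h-E)\,\ee^{\ii S/h}W_{\Phi^t\rho}v(t)\\
=h\,\ee^{\ii S/h}W_{\Phi^t\rho}\Big(D_t+\sum_{j<N}\eps^jH_j(t)^\w\Big)v(t)+\OO(h\eps^N\|v(t)\|_{C_N}).
\end{multline*}
The cutoff $\chi$ only affects the remainder, by pseudolocality and the decay of Schwartz functions.

\textbf{2.} Define $\MM(t)=\MM(t,\rho)$ by $(D_t+H_0(t)^\w)\MM(t)=0$ and $\MM(0)=\mathrm{Id}$. It quantizes the linearized flow. It is a cocycle, because $H_0(t)$ depends only on the point $\Phi^t\rho$. Put $\MM_0=\MM$ and
\[\MM_j(t)=-\ii\sum_{l=1}^j\int_0^t\MM(t)\MM(s)^{-1}H_l(s)^\w\MM_{j-l}(s)\,\dd s.\]
Conjugation by a metaplectic operator acts on Weyl symbols by a linear change of variables, and the composition of operators respects the parity of symbols. So $\MM_j=q_j^\w\MM$ with $(q_j)$ admissible. We take $v(t)=\sum_{j<N}\eps^j\MM_j(t)u$ in Step 1. Duhamel's formula and the unitarity of $U(t)$ give (i).

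\textbf{3.} In the fixed chart $\exp_x$, the same Taylor expansion gives
\[\frac{P_h-p(\rho)}{\sqrt h}W_\rho v=W_\rho\Big(\lambda^\w+\sum_{1\le j<N}\eps^j\widetilde H_j^\w\Big)v+\OO(\eps^N\|v\|_{C_N}).\]
Since $\sqrt h=h^\beta\eps$, the polynomial $\widetilde H_j$ has bounded coefficients and parity $(-1)^{j-1}$. We repeat Step 2 with time variable $\sigma$, and with $\ee^{-\ii\sigma\lambda^\w}$ in place of $\MM(t)$. Conjugation by this operator translates symbols by $\sigma H_p(\rho)$. Each integration from $0$ to $\sigma$ reverses the joint parity in $(\sigma,z)$. This proves (ii).

\textbf{4.} The symbol of $h^{-1/2}(P_h-p(\rho))$ in the rescaled chart is $\OO(\langle z\rangle^{m+1})$, with all its derivatives. So this operator maps $W_\rho v$ to $W_\rho v'$, up to $\OO(h^\infty)$ in every Sobolev norm, where each seminorm of $v'$ is bounded by a seminorm of $v$. By iteration,
\[\big\|\langle h^{-1/2}(P_h-p(\rho))\rangle^NW_\rho u\big\|\le C_N\|u\|_{C_N}.\]
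Now (iii) follows from the spectral theorem, since $\ee^{-x^2/2}\langle x-x'\rangle^{-N}\le C_N\langle x'\rangle^{-N}$.
\end{proof}

\subsection{Matrix elements of the propagator}
Set
\[k_t(\rho',\rho)=\langle U(t)\phi_\rho,\phi_{\rho'}\rangle,\qquad k_t^G(\rho',\rho)=\langle GU(t)\phi_\rho,\phi_{\rho'}\rangle.\]

\begin{prop}\label{prop:kernel}
Let $|t|\le5\tau$.
\begin{enumerate}[\normalfont(i)]
\item For $\rho,\rho'\in\Omega$ and all $N$,
\begin{align*}
|k_t(\rho',\rho)|&\le C_N\big\langle\dist(\rho',\Phi^t\rho)/\sqrt h\big\rangle^{-N},\\
|k_t^G(\rho',\rho)|&\le C_N\big\langle\dist(\rho',\Phi^t\rho)/\sqrt h\big\rangle^{-N}\big\langle(p(\rho')-E)/\sqrt h\big\rangle^{-N}.
\end{align*}
\item Let $\rho=(x,\xi)\in\Sigma$ and $\rho'=(x',\xi')=\Phi^t\rho$. Put $A=\dd\Phi^t(\rho)$, $\MM=\MM(t,\rho)$ and $\lambda=\dd p(\rho')$. For $z=(a,b)$ and $z'=(a',b')$, let
\[\vartheta=\frac{S(t,\rho)}h+\frac{\xi'\cdot a'-\xi\cdot a}{\sqrt h}.\]
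On the domain $|z|,|z'|\le h^{-1/4}$, $\sigma\in\R$, we have
\begin{align}
\ee^{-\ii\vartheta}k_t(\rho'\oplus\sqrt hz',\rho\oplus\sqrt hz)&\approx\langle\MM\g_z,\g_{z'}\rangle,\label{eq:k}\\
\ee^{-\ii\vartheta}k^G_{t+\sqrt h\sigma}(\rho'\oplus\sqrt hz',\rho\oplus\sqrt hz)&\approx\langle\ee^{-\ii\sigma\lambda^\w-\frac12(\lambda^\w)^2}\MM\g_z,\g_{z'}\rangle.\label{eq:kG}
\end{align}
Each right-hand side is a nonzero constant times the exponential of a complex quadratic form. They are bounded in modulus by
\[C\ee^{-c|z'-Az|^2}\qquad\text{and}\qquad C\ee^{-c|z'-Az-\sigma H_p(\rho')|^2-c\lambda(z')^2},\]
respectively.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{1.} The bound on $k_t$ holds for $|t|\le6\tau$, by \eqref{eq:nearby} at $z=0$, Lemma \ref{lem:prop}(i) and \eqref{eq:overlap}. The remainders can be absorbed because $\Omega$ is bounded. Formula \eqref{eq:G} gives the same bound for $k_t^G$, since the range $\sqrt h|\sigma|>\tau$ contributes $\OO(h^\infty)$. Also, $|k^G_t(\rho',\rho)|\le C\|G\phi_{\rho'}\|$, which is estimated by Lemma \ref{lem:prop}(iii). The geometric mean of the two bounds proves (i).

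\textbf{2.} Let $w=(\sigma,z,z')$. We combine \eqref{eq:nearby}, Lemma \ref{lem:prop}(i)--(ii) and \eqref{eq:isom}. All the seminorms involved grow polynomially in $w$. So $\ee^{-\ii\vartheta}k_{t+\sqrt h\sigma}$, evaluated as in \eqref{eq:k}, equals
\[\sum_{j<N}\eps^j\int q_j(y,w)\,\big(\ee^{-\ii\sigma\lambda^\w}\MM\g_z\big)(y)\,\overline{\g_{z'}(y)}\,\dd y+\OO(\eps^N\langle w\rangle^{C_N}).\]
The matrix $A$ ranges over a bounded set. Hence the factor multiplying $q_j$ is a constant times the exponential of a quadratic form in $(y,w)$, with bounded coefficients, whose real part is uniformly negative definite in $y$. Completing the square shows that the $j$-th integral is the $0$-th one times a polynomial in $w$, with bounded coefficients and the parity of $q_j$. Thus
\[\ee^{-\ii\vartheta}k_{t+\sqrt h\sigma}\approx\langle\ee^{-\ii\sigma\lambda^\w}\MM\g_z,\g_{z'}\rangle.\]
Setting $\sigma=0$ gives \eqref{eq:k}. By \eqref{eq:G}, applying $G$ amounts to a convolution in $\sigma$ with a standard Gaussian. Completing the square once more gives \eqref{eq:kG}.

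\textbf{3.} Up to a phase, $\ee^{-\ii\sigma\lambda^\w}\MM\g_z$ is the translate of the Gaussian $\MM\g_0$ by $Az+\sigma H_p(\rho')$. This gives the Gaussian decay in $z'-Az-\sigma H_p(\rho')$, which survives the convolution in $\sigma$. The spectral measure of $\lambda^\w$ in the state $\g_{z'}$ is Gaussian, with mean $\lambda(z')$ and variance $|\lambda|^2/2$. Therefore $\|\ee^{-(\lambda^\w)^2/2}\g_{z'}\|\le\ee^{-c\lambda(z')^2}$. We conclude by taking a geometric mean.
\end{proof}

\section{The short time trace}\label{sec:short}

\begin{prop}\label{prop:short}
There are coefficients $\mu'_{j,l}$, with $|\mu'_{j,l}|\le C_j$ and $\mu'_{0,0}=\mu_{\rm L}(\Sigma)$, such that for all $J\ge1$ and all smooth $\psi$ supported in $[-4\tau,4\tau]$,
\[\NN_G(\psi)=(2\pi h)^{1-d}\sum_{j<J}\hbar^j\sum_{l\le2j}\mu'_{j,l}\psi^{(l)}(0)+\OO(h^{-d}\hbar^{J/2}\|\psi\|_{C^{2J}}).\]
\end{prop}

\begin{proof}
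Assume $\|\psi\|_{C^{2J}}=1$. By Lemma \ref{lem:Pi},
\[\NN_G(\psi)=\int_\R\int_\Omega\psi(t)k_t^G(\rho,\rho)\,\dd\mu(\rho)\,\dd t+\OO(h^\infty).\]
Let $\mathbf n=\nabla p_0$. The map $(\rho_*,u)\mapsto\rho_*\oplus u\mathbf n(\rho_*)$ is a diffeomorphism from $\Sigma\times(-c,c)$ onto a neighborhood of $\Sigma$, since it is $C^1$-close to the corresponding map for $\Sigma_0$. In these coordinates, $\dd x\,\dd\xi=\mathcal J(\rho_*,u)\,\dd\mu_{\rm L}(\rho_*)\,\dd u$. The map is the restriction of a smooth map independent of $h$, so all the $u$-derivatives of $\mathcal J$ are bounded. With $\lambda=\dd p(\rho_*)$, we have $\mathcal J(\rho_*,0)=\lambda(\mathbf n)\ge c$.

Substitute $t=\sqrt h\sigma$ and $\rho=\rho_*\oplus\sqrt hu\mathbf n$. By Proposition \ref{prop:kernel}(i) and \eqref{eq:tau}, we can restrict to $|\sigma|,|u|\le h^{-\eta}$ at a cost $\OO(h^\infty)$, for any small $\eta>0$. There, \eqref{eq:kG} with $t=0$ and $z=z'=u\mathbf n$ gives
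\[k^G_{\sqrt h\sigma}(\rho,\rho)\approx F^0(\sigma,u):=\langle\ee^{-\ii\sigma\lambda^\w-\frac12(\lambda^\w)^2}\g_{u\mathbf n},\g_{u\mathbf n}\rangle,\qquad|F^0|\le C\ee^{-c(\sigma^2+u^2)}.\]
Expand this kernel, $\psi(\sqrt h\sigma)$ and $\mathcal J(\rho_*,\sqrt hu)$ to order $\eps^{2J}$. If $\eta$ is small in terms of $J$, the remainder contributes $\OO(h^{-d}\eps^J)$. The coefficient of $\eps^j$ is $F^0$ times a polynomial of parity $(-1)^j$, which is linear in $\psi(0),\dots,\psi^{(j)}(0)$. We extend the integration to $(\sigma,u)\in\R^2$, again at a cost $\OO(h^\infty)$, and the terms with $j$ odd vanish.

It remains to identify the first coefficient. The integral $\int F^0\dd\sigma$ is $2\pi$ times the value at $0$ of the Gaussian density with mean $u\lambda(\mathbf n)$ and variance $|\lambda|^2/2$. So $\lambda(\mathbf n)\iint F^0\dd\sigma\dd u=2\pi$, and the leading term is $2\pi h(2\pi h)^{-d}\mu_{\rm L}(\Sigma)\psi(0)$.
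\end{proof}

\section{The long time trace}\label{sec:long}

For $n\ge1$, let $I_n=[(n+2)\tau,(n+4)\tau]$. The essential point in the next statement is that $B$ does not depend on $J$.

\begin{prop}\label{prop:long}
There are a constant $B$ and coefficients $b^{(n)}_{\gamma,j,l}$, with $b^{(n)}_{\gamma,0,0}=1$ and $|b^{(n)}_{\gamma,j,l}|\le C_jn^{C_j}$, with the following property. Let $K>0$ and $J\ge1$. For $h<h_0(K,J)$, $1\le n\le K|\log h|$, and $\psi$ smooth and supported in $I_n$,
\[\NN_G(\psi)=\sum_{\gamma\in\PP,\ T_\gamma\in I_n}\mathcal A_\gamma\sum_{j<J}\hbar^j\sum_{l\le2j}b^{(n)}_{\gamma,j,l}\psi^{(l)}(T_\gamma)+\OO_{K,J}\big(B^n\hbar^{J/2}\|\psi\|_{C^{2J}}\big).\]
\end{prop}

The proof occupies \S\S\ref{ss:chains}--\ref{ss:gauss}. We set $N=2J$ and normalize $\|\psi\|_{C^N}=1$. We let
\[R=h^{-2\eta},\]
where $\eta\in(0,1/8)$ will be chosen small in terms of $N$ and $\beta$. For small $h$, any fixed constant and any fixed power of $n$ is at most $R$. We use the following elementary bound twice.

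\begin{lem}\label{lem:schur}
Let $x_0,\dots,x_n$ range over spaces of measure at most $V$, and put $x_{n+1}=x_0$. Suppose that $|K_{j_0}|\le\delta$ for one index $j_0$, and that $\sup_x\int|K_j(x',x)|\dd x'\le B_0$ for the other indices. Then
\[\int\prod_{j=0}^n|K_j(x_{j+1},x_j)|\,\dd x_0\cdots\dd x_n\le\delta B_0^nV.\]
\end{lem}

\begin{proof}
Bound $K_{j_0}$ by $\delta$, and integrate over $x_{j_0},x_{j_0-1},\dots,x_{j_0+1}$ in this cyclic order.
\end{proof}

\subsection{The trace as an integral over chains}\label{ss:chains}
The operators $G$ and $U(\tau)$ commute, and $\|\Pi U(\tau)\|\le1$. By Lemma \ref{lem:Pi} and induction,
\[\|U(\tau)^nG-(\Pi U(\tau))^n\Pi G\|_{\rm tr}\le(n+1)\|(1-\Pi)G\|_{\rm tr}=\OO(h^\infty).\]
Multiplying on the right by $U(t-n\tau)$ and taking the trace, we obtain
\begin{equation}\label{eq:path}
\NN_G(\psi)=\int_{\R\times\Omega^{n+1}}\psi(t)\,k^G_{t-n\tau}(\rho_0,\rho_n)\prod_{j<n}k_\tau(\rho_{j+1},\rho_j)\,\dd t\prod_{j=0}^n\dd\mu(\rho_j)+\OO(h^\infty).
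\end{equation}

Call a chain \emph{good} if all its jumps, as well as $|p(\rho_0)-E|$, are at most $h^{1/2-\eta}$. By Proposition \ref{prop:kernel}(i), the kernels in \eqref{eq:path} have uniformly bounded $L^1(\dd\mu)$ norms in their first variable. On a chain that is not good, one of them is $\OO(h^\infty)$. By Lemma \ref{lem:schur}, the integral of the \emph{absolute value} of the integrand over such chains is at most
\begin{equation}\label{eq:bad}
(n+1)\,C^nh^{-d}\,\OO(h^\infty)=\OO(h^\infty).
\end{equation}

\subsection{Localization around periodic orbits}
Let $\gamma\in\PP$ satisfy $\dist(T_\gamma,I_n)\le\tau/2$. Consider first the map
\begin{equation}\label{eq:tube}
(s,z)\mapsto\gamma(s)\oplus z,\qquad z\perp H_p(\gamma(s)).
\end{equation}
The curve $\gamma$ is bounded in $C^2$, so its normal bundle has local orthonormal frames with bounded derivative. In such a frame, the differential of \eqref{eq:tube} at $(s,z)$ is within $\OO(|s-s_0|+|z|)$ of its value at $(s_0,0)$, which is uniformly invertible. So \eqref{eq:tube} is a uniformly bi-Lipschitz diffeomorphism from $\{|s-s_0|<c,\ |z|<c\}$ onto a set containing a ball of fixed radius around $\gamma(s_0)$. Its Jacobian $\mathcal J_s(z)$ involves only first derivatives in $s$. It therefore has bounded $z$-derivatives of all orders, and $\mathcal J_s(0)=|H_p(\gamma(s))|$.

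With $\gamma_j=\gamma(s+j\tau)$, let $\mathcal V_\gamma$ be the set of chains
\begin{equation}\label{eq:param}
t=T_\gamma+\sqrt h\sigma,\qquad\rho_j=\gamma_j\oplus\sqrt hz_j\quad(0\le j\le n),
\end{equation}
where $s\in\R/T_\gamma^\#\mathbf Z$, and $w=(\sigma,z_0,\dots,z_n)\in\mathcal E_s$ satisfies $|w|_\infty\le R$.

\begin{lem}\label{lem:cells}
For small $h$, every good chain with $t\in I_n$ lies in some $\mathcal V_\gamma$. A chain has at most one representation \eqref{eq:param} by a triple $(\gamma,s,w)$.
\end{lem}

\begin{proof}
The flow preserves $p$, so a good chain satisfies $|p(\rho_j)-E|\le Cnh^{1/2-\eta}$ for all $j$. Apply Lemma \ref{lem:closing}(i) and add up the errors in the transit times. We get $\gamma$ and $s_0$ with
\[|t-T_\gamma|+\max_j\dist(\rho_j,\gamma(s_0+j\tau))\le Cn^2h^{1/2-\eta}.\]
Write $\rho_0$ in the coordinates \eqref{eq:tube}. This replaces $s_0$ by $s=s_0+\OO(n^2h^{1/2-\eta})$, and gives \eqref{eq:param} with $|w|_\infty\le Cn^2h^{-\eta}\le R$.

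Suppose that $(\gamma,s,w)$ and $(\gamma',s',w')$ give the same chain. Then Lemma \ref{lem:closing}(ii) applies with $\nu=C\sqrt hR$. So $\gamma=\gamma'$, and $s-s'=\OO(\sqrt hR)$ modulo $T_\gamma^\#$. The local injectivity of \eqref{eq:tube} gives $s=s'$, and then $w=w'$.
\end{proof}

By \eqref{eq:bad} and Lemma \ref{lem:cells},
\begin{equation}\label{eq:sum}
\NN_G(\psi)=\sum_\gamma\NN_\gamma+\OO(h^\infty),
\end{equation}
where $\NN_\gamma$ is the integral \eqref{eq:path} restricted to $\mathcal V_\gamma$.

We make the change of variables \eqref{eq:param} in $\NN_\gamma$. It is triangular, and $z\mapsto\gamma_j\oplus z$ preserves volume. So the measure becomes $(2\pi)^{-d(n+1)}\mathcal J_s(\sqrt hz_0)\,\dd s\,\dd w$, with no power of $h$ left. For $i<n$, let $F_i(z_{i+1},z_i)$ be the left-hand side of \eqref{eq:k} for $\rho=\gamma_i$ and time $\tau$. Let $F_n(\sigma,z_0,z_n)$ be the left-hand side of \eqref{eq:kG} for $\rho=\gamma_n$ and time $T_\gamma-n\tau$. In the sum of the corresponding phases $\vartheta$, the terms linear in the $z_i$ cancel around the cycle, and the others add up to $S(\gamma)/h$. Setting
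\[F_{n+1}(\sigma,z_0)=\psi(T_\gamma+\sqrt h\sigma)\,\mathcal J_s(\sqrt hz_0)/\mathcal J_s(0),\]
we arrive at
\begin{equation}\label{eq:Ngamma}
\NN_\gamma=\ee^{\ii S(\gamma)/h}\int_0^{T_\gamma^\#}\frac{|H_p(\gamma(s))|}{(2\pi)^{d(n+1)}}\int_{|w|_\infty\le R}\ \prod_{i=0}^{n+1}F_i\,\dd w\,\dd s.
\end{equation}

\subsection{Reduction to a Gaussian integral}\label{ss:gauss}
Fix $s$. For $i\le n$, let $F_i^0$ be the right-hand side of \eqref{eq:k} or \eqref{eq:kG} corresponding to $F_i$, and put $F^0=\prod_{i\le n}F_i^0$.

\medskip\noindent\textbf{1. Expansion of each factor.}
By Proposition \ref{prop:kernel}(ii) for $i\le n$, and by Taylor's formula for $i=n+1$ (with $F_{n+1}^0=1$), we have on $\{|w|_\infty\le R\}$
\[|F_i-\widetilde F_i|\le\eps^NR^{C_N},\qquad\widetilde F_i:=F_i^0\sum_{j<N}\eps^jq_{i,j}.\]
Here $(q_{i,j})_j$ is admissible for $i\le n$. The polynomial $q_{n+1,j}$ is homogeneous of degree $j$. It is linear in $\psi(T_\gamma),\dots,\psi^{(j)}(T_\gamma)$, with bounded coefficients, and $q_{n+1,0}=\psi(T_\gamma)$. On the same set, $|q_{i,j}|\le R^{C_N}$ for $1\le j<N$.

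If $\eta$ is small in terms of $N$, and $h$ is small, it follows that $|F_i|$ and $|\widetilde F_i|$ are at most $2|F_i^0|+R^{-2d}$. For $i\le n$, the Gaussian bounds of Proposition \ref{prop:kernel}(ii) then show that their integrals over $|z_{i+1}|\le R$ are at most a constant $B_0$ \emph{independent of $N$}. For $i=n$, this integral is over $z_0\perp H_p(\gamma_0)$, at fixed $\sigma$. Likewise $|F_{n+1}|$ and $|\widetilde F_{n+1}|$ are at most $3$.

We replace the $F_i$ by the $\widetilde F_i$ one at a time, and apply Lemma \ref{lem:schur} at fixed $\sigma$. This changes the inner integral of \eqref{eq:Ngamma} by at most $B_0^n\eps^NR^{C_N}$.

\medskip\noindent\textbf{2. Expansion of the product.}
Write $\prod_i\widetilde F_i=F^0\sum_j\eps^jQ_j$. The polynomial $Q_j$ is a sum of at most $(n+2)^j$ products $\prod_iq_{i,j_i}$ with $\sum j_i=j$. Hence $|Q_j|\le((n+2)R^{C_N})^j$ for $|w|_\infty\le R$. By Lemma \ref{lem:schur} again, dropping the terms $j\ge N$ costs at most $B_0^n\eps^NR^{C_N}$. We now fix $\eta$ so small that the errors of Steps 1 and 2 are at most $B_0^n\eps^{N/2}$.

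For $j<N$, we have
\[Q_j=\sum_{l\le j}\psi^{(l)}(T_\gamma)\,Q_{j,l},\qquad Q_{0,0}=1.\]
The polynomial $Q_{j,l}$ does not depend on $\psi$, $N$ or $\eta$. It has parity $(-1)^j$ and degree at most $C_j$, and the moduli of its coefficients add up to at most $C_j(n+2)^j$.

\medskip\noindent\textbf{3. Removal of the cutoff.}
Let $|w|$ be the Euclidean norm on $\mathcal E_s$. By Proposition \ref{prop:kernel}(ii) and Lemma \ref{lem:closing}(iii),
\begin{equation}\label{eq:coercive}
|F^0(w)|\le C^{n+1}\ee^{-c\mathcal D(w)^2}\le C^{n+1}\ee^{-cn^{-5}|w|^2}.
\end{equation}
Since $\dim\mathcal E_s=2d(n+1)$, we get for $j<N$
\[\int_{|w|_\infty>R}|F^0Q_j|\,\dd w\le C_N(Cn)^{Cn+C_N}\ee^{-cn^{-5}R^2}.\]
This is $\OO(h^\infty)$, because $n\le K|\log h|$ while $R^2=h^{-4\eta}$. So we may integrate over all of $\mathcal E_s$.

\medskip\noindent\textbf{4. Gaussian moments.}
Write $F^0(w)=F^0(0)\ee^{-\frac12\mathcal Bw\cdot w}$, with $\mathcal B$ complex symmetric. Letting $|w|\to\infty$ in \eqref{eq:coercive} gives $\operatorname{Re}\mathcal B\ge cn^{-5}$. For a complex vector $v$, we have $\operatorname{Re}(\mathcal Bv\cdot\bar v)=(\operatorname{Re}\mathcal B)v\cdot\bar v$. Hence
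\[\|\mathcal B^{-1}\|\le Cn^5.\]
For any polynomial $Q$, Wick's formula states that
\[\int F^0Q\,\dd w=[Q]_s\int F^0\,\dd w,\qquad[Q]_s:=\big(\ee^{\frac12\mathcal B^{-1}\partial_w\cdot\partial_w}Q\big)(0).\]
So $[Q_{j,l}]_s=0$ for odd $j$, and $|[Q_{j,l}]_s|\le C_jn^{C_j}$ in general. In this step we take no absolute value under the integral sign, so the corrections are small relative to $\int F^0$ itself.

We prove in Proposition \ref{prop:lead} that
\[\mathcal I:=\frac{|H_p(\gamma(s))|}{(2\pi)^{d(n+1)}}\int_{\mathcal E_s}F^0\,\dd w=\frac{\ee^{-\ii\frac\pi2\mathfrak m_\gamma}}{|\det(I-P_\gamma)|^{\frac12}}.\]
Define
\begin{equation}\label{eq:b}
b^{(n)}_{\gamma,j,l}:=\frac1{T_\gamma^\#}\int_0^{T_\gamma^\#}[Q_{2j,l}]_s\,\dd s.
\end{equation}
This definition and the bound $|b^{(n)}_{\gamma,j,l}|\le C_jn^{C_j}$ are valid for every $n$. They involve only Taylor coefficients along $\gamma$. Returning to \eqref{eq:Ngamma}, we have shown that
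\[\NN_\gamma=\mathcal A_\gamma\sum_{j<J}\hbar^j\sum_{l\le2j}b^{(n)}_{\gamma,j,l}\psi^{(l)}(T_\gamma)+\OO(nB_0^n\hbar^{J/2}).\]
By Lemma \ref{lem:compare}, the sum \eqref{eq:sum} has at most $C^n$ terms. This proves Proposition \ref{prop:long}.\qed

\subsection{The long time trace formula}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\psi(t)=L^{-1}\widehat f(t/L)$, and let $J_1\ge J'$ be a large integer. Apply Lemma \ref{lem:energy} with $N=J_1$. Fix an even smooth function $\omega$, supported in $[-1,1]$, whose integer translates add up to $1$. Split each $\psi^{(2j)}$ using the functions $\omega(t/\tau-i)$, $i\in\mathbf Z$.

The pieces with $|i|\le3$ are treated together by Proposition \ref{prop:short}. Their cutoff equals $1$ near $0$ and vanishes near all periods. A piece with $i\ge4$ is treated by Proposition \ref{prop:long}, with $n=i-3\le L/\tau$. The pieces with $i\le-4$ follow by complex conjugation, since $\Tr(GU(-t))=\overline{\Tr(GU(t))}$ and reversing the sign of the iterate conjugates $\mathcal A_\gamma$. We use $J_1$ terms in both propositions. The errors add up to
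\[\OO\big(L\,B^{L/\tau}h^{-d}\hbar^{J_1/2}\|\widehat f\|_{C^k}\big),\qquad k=4J_1+k_0.\]
Since $B$ does not depend on $J_1$, this is $\OO(\hbar^J\|\widehat f\|_{C^k})$ when $J_1$ is large in terms of $K$ and $J$.

Now write $h=h^{2\beta}\hbar$ in Lemma \ref{lem:energy}, apply the Leibniz rule, and collect powers of $\hbar$. The coefficient of $\hbar^j$ contains at most $2j$ derivatives of $\psi$, and it does not depend on $J_1$ once $J_1>j$. This defines $\mu_{j,l}$ and $c_{\gamma,j,l}$, with the stated properties. The Weyl terms with $j\ge J'$ are $\OO(\hbar^J\|\widehat f\|_{C^k})$. The orbit terms with $j\ge J$ add up to $\OO(\hbar^JL^CZ(L)\|\widehat f\|_{C^k})$. This proves \eqref{eq:main}. The bound on $Z(L)$ is part of Lemma \ref{lem:compare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lead}]
By Lemma \ref{lem:compare},
\begin{equation}\label{eq:Z}
Z(T)\le\ee^{C\theta T}Z_0\big((1+C\theta)T\big)\qquad\text{for all }T>0.
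\end{equation}
Here $\theta L\to0$ and $\hbar\le h^\kappa$. So the error in Theorem \ref{thm:main} with $J=1$ is $\OO(h^\kappa L^CZ_0(L+1)\|\widehat f\|_{C^k})$. Next, replace the period, the primitive period and the determinant of each $\tilde\gamma$ by those of $\gamma$. Only orbits with $|T_\gamma|\le L+1$ are involved. By Lemma \ref{lem:compare}, the term of $\gamma$ changes by $\OO(\theta L^2|\det(I-P_\gamma)|^{-1/2}\|\widehat f\|_{C^1})$. We conclude using $L^CZ_0(L+1)=\OO(\ee^{aL})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
Fix $a'\in(\Press,a)$. By \eqref{eq:Z}, for small $h$ we have $Z(T)\le C\ee^{a'T}$ for all $T$. So for each $C$, the series
\begin{equation}\label{eq:series}
\sum_{\gamma\in\PP}\langle T_\gamma\rangle^C|\det(I-P_\gamma)|^{-\frac12}\ee^{-a|T_\gamma|}
\end{equation}
is bounded uniformly in $h$. Its tail over $|T_\gamma|\ge T$ is $\OO(\ee^{-(a-a')T/2})$.

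Let $T=K|\log h|$ and $\psi(t)=\widehat f(t)\omega_0(t/T)$, where $\omega_0$ is a smooth cutoff supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. By Lemma \ref{lem:energy}, $\NN(\widehat f-\psi)=\OO(h^{aK/2-d})$. Choose $K$ so large that this error, and the tails of \eqref{eq:series} beyond $T/2$, are $\OO(\hbar^J)$.

Now compute $\NN(\psi)$ by Theorem \ref{thm:main}, with $L=T$ and the test function whose Fourier transform is $t\mapsto T\psi(Tt)$. Its $C^k$ norm is $\OO(T^{k+1})$. We keep so many terms that the remainder is $\OO(\hbar^J)$. By \eqref{eq:series}, the orbit terms with $j\ge J$ are also $\OO(\hbar^J)$, and so are the Weyl terms with $j\ge J'$. In the other terms, the tail bound lets us replace $\psi$ by $\widehat f$.
\end{proof}

\section{Metaplectic operators}\label{sec:meta}

It remains to compute $\mathcal I$. Choose a continuous basis of the weak unstable space of $\Phi^t$ along $\gamma(s+t)$, $0\le t\le T_\gamma$. Let $Y_t$ and $\Xi_t$ be the $d\times d$ matrices of its horizontal and vertical components in a parallel orthonormal frame. The space is Lagrangian, so $Y_t-\ii\Xi_t$ is invertible. Following \cite{CRL90,Moy}, the Maslov index is the integer
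\begin{equation}\label{eq:maslov}
\mathfrak m_\gamma=\frac1\pi\Big[\arg\det(Y_t-\ii\Xi_t)\Big]_{t=0}^{t=T_\gamma}.
\end{equation}

\begin{prop}\label{prop:lead}
We have $\mathcal I=\ee^{-\ii\frac\pi2\mathfrak m_\gamma}|\det(I-P_\gamma)|^{-\frac12}$.
\end{prop}

\begin{proof}
\textbf{1.} Let $X=H_p(\gamma_0)$, $\lambda=\dd p(\gamma_0)$ and $\MM=\MM(T_\gamma,\gamma_0)$. The integral $\mathcal I$ converges absolutely by \eqref{eq:coercive}. We integrate out $z_1,\dots,z_n$, using $(2\pi)^{-d}\int\langle\cdot,\g_z\rangle\g_z\,\dd z=\mathrm{Id}$ and the cocycle property:
\[\mathcal I=\frac{|X|}{(2\pi)^d}\int_{X^\perp}\int_\R\big\langle\ee^{-\ii\sigma\lambda^\w-\frac12(\lambda^\w)^2}\MM\TT_z\g_0,\TT_z\g_0\big\rangle\,\dd\sigma\,\dd z.\]
The operator $\lambda^\w$ commutes with $\MM$ and generates the translations along $X$. So the integrand does not change when $z$ is shifted along $X$. We may therefore replace $X^\perp$ and $|X|\dd z$ by any hyperplane transverse to $X$, with the measure obtained by contracting the symplectic volume with $X$.

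\textbf{2.} Choose linear symplectic coordinates $(y_1,y',\xi_1,\xi')$ on $T_{\gamma_0}T^*M$ such that $X=\partial_{y_1}$ and $\lambda=\xi_1$, and such that the unstable and stable spaces are spanned by the $\partial_{y'}$ and the $\partial_{\xi'}$ respectively. The map $\dd\Phi^{T_\gamma}$ preserves these two spaces, the symplectic orthogonal of their sum, and $X$. So it has the form
\[(y_1,y',\xi_1,\xi')\mapsto(y_1+b_0\xi_1,\ \Lambda y',\ \xi_1,\ \Lambda^{-\top}\xi').\]
Let $\mathcal S$ be a metaplectic operator quantizing this choice of coordinates. A unitary quantization of a linear symplectic map is unique up to a phase. Hence, for some $\varpi$ with $|\varpi|=1$,
\begin{equation}\label{eq:model}
\mathcal S^{-1}\MM\mathcal S=\varpi\,\ee^{-\frac\ii2b_0D_{y_1}^2}\otimes\MM',\qquad\MM'u(y')=|\det\Lambda|^{-\frac12}u(\Lambda^{-1}y').
\end{equation}

Put $v=\mathcal S^{-1}\g_0$ and $v_{\xi_1}(y')=\int\ee^{\ii\xi_1y_1}v(y_1,y')\dd y_1$. For Schwartz functions $u_1,u_2$, we have
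\[\int_\R\langle\ee^{-\ii\sigma D_{y_1}}u_1,u_2\rangle\,\dd\sigma=\Big\langle\int u_1\dd y_1,\int u_2\dd y_1\Big\rangle_{L^2(\R^{d-1})}.\]
Applying $\ee^{-\frac12(1+\ii b_0)D_{y_1}^2}$ to $u_1$ does not change $\int u_1\dd y_1$. Using the hyperplane $y_1=0$, we get
\[\mathcal I=\frac\varpi{(2\pi)^d}\int_\R\int_{\R^{2d-2}}\langle\MM'\TT_{z'}v_{\xi_1},\TT_{z'}v_{\xi_1}\rangle\,\dd z'\,\dd\xi_1.\]
For $z'=(a,b)$ and a Schwartz function $u$ on $\R^{d-1}$,
\[\langle\MM'\TT_{z'}u,\TT_{z'}u\rangle=|\det\Lambda|^{-\frac12}\int\ee^{\ii b\cdot(\Lambda^{-1}-I)y'}u(\Lambda^{-1}y'-a)\,\overline{u(y'-a)}\,\dd y'.\]
By Fourier inversion in $b$, and then integration in $a$, the integral of this over $z'$ is
\[\frac{(2\pi)^{d-1}\|u\|^2}{|\det\Lambda|^{\frac12}|\det(I-\Lambda^{-1})|}=\frac{(2\pi)^{d-1}\|u\|^2}{|\det(I-P_\gamma)|^{\frac12}}.\]
Since $\int\|v_{\xi_1}\|^2\dd\xi_1=2\pi$, we conclude that $\mathcal I=\varpi|\det(I-P_\gamma)|^{-\frac12}$.

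\textbf{3.} We identify $\varpi$. Let $\mathcal U$ be an element of the metaplectic group lying over $\left(\begin{smallmatrix}Y&Y'\\\Xi&\Xi'\end{smallmatrix}\right)$. Its action on Gaussians is classical \cite[Chapter 4]{Fo89}: if $\Gamma$ is symmetric and $\operatorname{Im}\Gamma>0$, then
\[\mathcal U\,\ee^{\frac\ii2\Gamma y\cdot y}=\pm\det(Y+Y'\Gamma)^{-\frac12}\,\ee^{\frac\ii2(\Xi+\Xi'\Gamma)(Y+Y'\Gamma)^{-1}y\cdot y}.\]
Pair this with $\g_0$, take the square, and let $\Gamma=\ii\delta I$ with $\delta\to0^+$. For the constant function $1$, viewed as a tempered distribution, we find
\[\langle\mathcal U1,\g_0\rangle^2\,\det(Y-\ii\Xi)=(2\sqrt\pi)^d.\]
Apply this to $\mathcal U=\MM(t,\gamma_0)\mathcal S$, written in a parallel orthonormal frame. The first $d$ columns of its symplectic matrix form a basis of the weak unstable space at $\gamma(s+t)$. By \eqref{eq:maslov}, the argument of the continuous nonvanishing function
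\[t\mapsto\langle\MM(t,\gamma_0)\mathcal S1,\g_0\rangle\]
changes by $-\frac\pi2\mathfrak m_\gamma$ between $0$ and $T_\gamma$. This function does not depend on the frame, because $\g_0$ is invariant under the full orthogonal group. On the other hand, \eqref{eq:model} gives $\MM\mathcal S1=\varpi|\det\Lambda|^{-\frac12}\mathcal S1$. Therefore $\varpi=\ee^{-\ii\frac\pi2\mathfrak m_\gamma}$.
\end{proof}

\appendix
\section{Semiclassical analysis on manifolds}\label{app}

We identify functions with half-densities using the Riemannian volume. In a fixed finite atlas, we set
\[\|a\|_{m,k}=\max_{|\alpha|+|\alpha'|\le k}\ \sup\,\langle\xi\rangle^{|\alpha'|-m}|\partial_x^\alpha\partial_\xi^{\alpha'}a|.\]
As in \cite[Appendix A]{Moy}, $\Op_h^M(a)$ is a sum of local Weyl quantizations $\chi_i\Op_h^\w(\chi_i'a)\chi_i$ in volume preserving charts, where $\sum\chi_i^2=1$ and $\chi_i'=1$ near the support of $\chi_i$. An operator is \emph{negligible} if it is $\OO(h^\infty)$ between any two Sobolev spaces. One may add a self-adjoint negligible operator to $P_h$, as is needed to write $h^2\Delta_g+V$ in this form.

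We use the following standard facts about the calculus with $\beta<1/2$. See \cite[Chapters 7--9]{DS99} and \cite[Chapters 4, 9, 14]{Zw12}, and \cite[Appendix A]{Moy} for an account of these symbol classes on manifolds.

\begin{prop}\label{prop:calc}
Under Assumptions \ref{as1} and \ref{as2}, the following holds for small $h$.
\begin{enumerate}[\normalfont(i)]
\item $P_h$ is self-adjoint with domain $H^m(M)$, and $\Tr\langle P_h-E\rangle^{-k_0}\le Ch^{-d}$ for some $k_0$.
\item For $\chi_1\in C_c^\infty(\R)$ and any $N$, we have $\chi_1(P_h)=\Op_h^M(a_N)+\OO(h^N)_{H_h^{-N}\to H_h^N}$, where $a_N$ is supported in $p^{-1}(\operatorname{supp}\chi_1)$ and $\|a_N\|_{C^k}\le C_{N,k}h^{-\beta k}$.
\item Let $\chi_1,\chi_2$ be cutoffs in a chart, with $\chi_2=1$ near the support of $\chi_1$. Then $(1-\chi_2)P_h\chi_1$ is negligible. Acting on half-densities in the chart, $\chi_2P_h\chi_1$ equals $\chi_2\Op_h^\w(p'+r')\chi_1$ up to a negligible operator. Here $p'$ and $r'$ satisfy \eqref{eq:symb}, and $p'$ is the expression of $p$ over the support of $\chi_2$. The symbols depend continuously on the chart, and the bounds are uniform over compact families of charts.
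\end{enumerate}
\end{prop}

The bound on $r'$ in (iii) comes from the change of variables formula for the Weyl quantization on half-densities. That formula has no term of order $h$. Its term of order $h^j$ contains at most $2j$ derivatives of $p$, and so has size $h^{j-\beta(2j-2)}\le h^{2-2\beta}$ for $j\ge2$.

\end{document}
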